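\documentclass[leqno,12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof\ \ }}
\newcommand{\pfof}[1]{\noindent{\bf Proof of #1\ \ }}
\newcommand{\finpf}{\hfill{$\Box$}\par\bigskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\cP}{{\cal P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\textbf{\normalsize
CONVEX LIFTS OF THE CUT POLYTOPE HAVE EXPONENTIAL DEGREE}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convex set that projects onto the cut polytope needs either
exponentially many variables or polynomial constraints of exponential
total degree. For slices of hyperbolicity cones the degree is
exponential, however many variables are used. The solution of the Lax
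conjecture leads to lower bounds for approximate hyperbolic formulations,
and to a nearly optimal bound for the traveling salesman polytope.
\end{abstract}

A homogeneous real polynomial $p$ of degree $d$ on $\R^N$ is
{\em hyperbolic} with respect to $e$ when $p(e)\ne0$ and the $d$ roots of
$t\mapsto p(w-te)$ are real for every $w\in\R^N$. These roots are the
{\em eigenvalues} $\lambda_i(w)$, and the vectors with positive eigenvalues
form the {\em hyperbolicity cone}. By \cite{Gar59}, this cone is convex, it
is the connected component of $e$ in $\{p\ne0\}$, and any of its points can
replace $e$ without changing it. The product of the coordinates gives the
positive orthant, and the determinant gives the positive definite matrices.

A {\em lift} of a set $Q$ is a convex set $C\subset\R^N$ that some affine
map $\pi$ carries onto $Q$. Linear optimization over $Q$ then reduces to
linear optimization over $C$. We measure lifts in two ways, always taking
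$N,d\ge1$. We call $C$ {\em hyperbolic of degree $d$} if it is the
intersection of an affine subspace with the closed hyperbolicity cone of a
polynomial of degree $d$. Linear programs with $d$ inequalities and
semidefinite programs with $d$-by-$d$ matrices are examples. We say that $C$
has a {\em description of degree $d$} if it is defined by a Boolean
combination of sign conditions on polynomials whose degrees sum to at most
$d$. The individual conditions need not be convex.

Three facts motivate the study of lifts in this generality:
\begin{enumerate}
\item[(i)]
the barrier parameter of a hyperbolic program, which governs the number of
interior point iterations, is its degree, whatever the dimension \cite{Gul97};
\item[(ii)]
some hyperbolicity cones have no semidefinite lift \cite{OA1}, which answers
the closing question of Lewis, Parrilo and Ramana \cite{LPR05};
\item[(iii)]
the standard polytopes of combinatorial optimization have no small linear
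\cite{FMPTW} or semidefinite \cite{LRS15} lifts, but the proofs work with
nonnegative or semidefinite matrix factorizations.
\end{enumerate}
Can richer convex constraints succeed where linear and semidefinite ones
fail? This is the question of Yannakakis \cite{Yan91}, posed for nonlinear
convex programming. The potential of hyperbolicity cones in combinatorial
optimization is raised explicitly in \cite{RRSW}.

For a nonempty set $V\subset\{0,1\}^n$, with $n\ge2$, quadratic optimization
over $V$ is linear optimization over the polytope
\[
P(V)=\operatorname{conv}\{zz^T:z\in V\}.
\]
The {\em correlation polytope} $P_n=P(\{0,1\}^n)$ is linearly isomorphic to
the cut polytope of the complete graph on $n+1$ vertices \cite{DL97}. The
simplex with $|V|$ vertices is a lift of $P(V)$, and is hyperbolic of degree
$|V|$. Our main result says that, up to polynomial changes, nothing does
better.

\begin{thm}\label{main}
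For each $\epsilon>0$ there is a constant $c$ such that the following hold
for all $n\ge2$ and all nonempty $V\subset\{0,1\}^n$.
\begin{enumerate}
\item[(a)]
If a lift of $P(V)$ in $\R^N$ has a description of degree $d$, then
\[
N^2d^5\ge n^{-c}|V|^{1-\epsilon}.
\]
\item[(b)]
If a lift of $P(V)$, in any dimension, is hyperbolic of degree $d$, then
\[
d^7\ge n^{-c}|V|^{1-\epsilon}.
\]
\end{enumerate}
\end{thm}

\noindent
In particular, the least degree of a hyperbolic lift of the cut polytope is
$2^{\Theta(n)}$. For comparison, the bound $2^{\Omega(n)}$ for linear lifts is
due to Fiorini, Massar, Pokutta, Tiwary and de Wolf \cite{FMPTW}, and the
bound $2^{\Omega(n^{2/13})}$ for semidefinite lifts to Lee, Raghavendra and
Steurer \cite{LRS15}. Recent work gives exponential semidefinite bounds for
constraint satisfaction \cite{KL26} and for perfect matchings \cite{OA2}.
Algebraic degree has been used before to bound semidefinite lifts
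\cite{FS18}, but through the boundary of the projected set, at an exponential
loss. We count boundary points in the lift itself.

For hyperbolic lifts we also prove two results about approximation. Both rest
on the truth of the Lax conjecture, and both fail for general polynomial
constraints. We measure distances between sets in the maximum norm.

\begin{thm}\label{robust}
For all large $n$, if $Q$ contains $P_n$ and lies within distance $n^{-10}$
of it, then every hyperbolic lift of $Q$ has degree at least
$2^{n/(11\log_2n)}$.
\end{thm}

The second result concerns one fixed convex body,
\[
{\cal M}=\operatorname{conv}\{(x^\alpha)_{|\alpha|\le4}:x\in[0,1]^{20}\}.
\]
It excludes any hyperbolic analogue, for quartic optimization, of the
approximations of size $O(\log(1/\epsilon))$ that Ben-Tal and Nemirovski
\cite{BN01} found for the disc.

\begin{thm}\label{fixed}
There is a constant $\gamma>0$ such that, for all small $\epsilon>0$, every
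hyperbolic lift of a set within Hausdorff distance $\epsilon$ of ${\cal M}$
has degree at least $\epsilon^{-\gamma}$.
\end{thm}

\begin{cor}\label{tsp}
Every hyperbolic lift of the traveling salesman polytope on $n$ cities has
degree at least $\exp(n^{1-o(1)})$.
\end{cor}

\noindent
(Dynamic programming gives a linear lift of size $2^{O(n)}$.)

All three proofs average the lifted points over the fibers of a random linear
map. The averages turn out to vary very smoothly with the fiber, however the
lift was chosen. We first normalize the lift, in the spirit of \cite{BDP15}.

Let $V$ be a finite set, and let $w_z$, for $z\in V$, be points of a convex
set $C\subset\R^N$. Denote the unit vectors of $\R^V$ by $\one_z$, and for
$y\in\R^V$ write
\[
m(y)=\sum_zy_z,\qquad w(y)=\frac1{m(y)}\sum_zy_zw_z\quad(m(y)\ne0).
\]
A {\em Euclidean seminorm} is the square root of a positive semidefinite
quadratic form. We extend it to complex vectors by the corresponding
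Hermitian form.

\begin{prop}\label{normal}
There exist an open convex cone $K\subset\R^V$, a probability vector $e$,
and a Euclidean seminorm such that, with $R=2N$,
\begin{enumerate}
\item[(i)]
$K$ contains the open positive orthant, and each $y\in K$ satisfies $m(y)>0$
and $w(y)\in C$;
\item[(ii)]
$e+y\in K$ whenever $\|y\|<1$;
\item[(iii)]
$\|\one_z\|\le R$ for all $z\in V$.
\end{enumerate}
If $C$ is hyperbolic of degree $d$, we can instead take $R=d+1$, with $K$ the
hyperbolicity cone of a polynomial $q$ of degree at most $R$.
\end{prop}

\pf
Let $C_0$ be the convex hull of the points $w_z$, and let $K$ consist of those
$y$ with $m(y)>0$ and $w(y)$ in the relative interior of $C_0$. By John's
theorem, there are a probability vector $e$ and a Euclidean norm $|\cdot|$
such that, within its affine hull, $C_0$ lies between the balls of radii $1$
and $N$ about $w(e)$. Put
\[
v(y)=\sum_zy_z(w_z-w(e)),\qquad \|y\|^2=2m(y)^2+2|v(y)|^2.
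\]
Properties (i) and (iii) are clear. If $\|y\|<1$, then $|v(y)|<1+m(y)$. Since
$w(e+y)=w(e)+v(y)/(1+m(y))$, property (ii) follows.

Now suppose $C$ is hyperbolic, with polynomial $p$ and direction $e_0$. Expand
\[
p\Big(\sum_zy_zw_z+te_0\Big)=t^jq_0(y)+t^{j+1}q_1(y)+\cdots,
\qquad q_0\not\equiv0.
\]
When $t$ and all the $y_z$ have positive imaginary part, the left side is
nonzero, because the imaginary part of its argument lies in the hyperbolicity
cone. Letting $t\to0$, Hurwitz's theorem shows that $q=mq_0$ has no zero $y$
with all imaginary parts positive. Being real and homogeneous, $q$ is
therefore hyperbolic with respect to every positive vector. Let $K$ be its
hyperbolicity cone. On $K$ we have $m>0$, and $\sum y_zw_z$ has exactly $j$
zero eigenvalues. Its other eigenvalues are positive for positive $y$, and
hence throughout the connected set $K$. This proves (i).

Let $e$ maximize $|q|$ over the probability vectors. Then $e\in K$, and with
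eigenvalues taken with respect to $e$ we have
$q(e+ty)=q(e)\prod_i(1+t\lambda_i(y))$. Comparing coefficients shows that
$\sum_i\lambda_i(y)$ is linear in $y$, and that
$\|y\|^2=\sum_i\lambda_i(y)^2$ is a quadratic form. Property (ii) is
immediate. The choice of $e$ gives $\sum_i\lambda_i(\one_z-e)\le0$. Thus the
eigenvalues of $\one_z$, which are nonnegative, sum to at most $\deg q$, and
(iii) follows.
\finpf

Call $g\in\R^V$ {\em valid} if $\ip gy=\sum g_zy_z$ is nonnegative on $K$. By
(i), the values at the points $w_z$ of any affine function nonnegative on $C$
form a valid vector. By (ii), every valid $g$ satisfies
\begin{equation}\label{dual}
|\ip gy|\le\ip ge\|y\|\le(\max_zg_z)\|y\|\qquad(y\in\R^V).
\end{equation}
In particular $|m(y)|\le\|y\|$. Note also that adding a nonnegative vector to
a point of $K$ leaves it in $K$.

The next result supplies the smoothness. It is a vector-valued form of the
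fact that random subset sums are good hash functions \cite{IN96}.

\begin{prop}\label{hash}
Let $V\subset\{0,1\}^n$ have $S$ elements, and suppose a Euclidean seminorm
satisfies $\|\one_z\|\le R$ for all $z\in V$. For any integers $J\ge1$ and
$U\ge4n$ there is a $J$-by-$n$ matrix $A$, with entries in $\{1,\ldots,U\}$,
such that the function
\[
F(\theta)=\frac1S\sum_{z\in V}\exp(2\pi i\,\theta\cdot Az)\one_z
\qquad(\theta\in\R^J)
\]
satisfies
\[
\int_{n/U\le|\theta|_\infty\le1/2}\|F(\theta)\|^2\,d\theta\le\frac{2R^2}S.
\]
\end{prop}

\pf
Choose the entries independently and uniformly, and fix $\theta$ in the region
of integration. For a column $a$ of $A$, summing a geometric series shows that
$\zeta={\bf E}\exp(2\pi i\,\theta\cdot a)$ has modulus at most
$1/(2U|\theta|_\infty)\le1/(2n)$. The matrix with entries
${\bf E}\exp(2\pi i\,\theta\cdot A(z-z'))$, for $z,z'\in V$, is a principal
submatrix of
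\[
\begin{pmatrix}1&\bar\zeta\\ \zeta&1\end{pmatrix}^{\otimes n},
\]
so its operator norm is at most $(1+1/(2n))^n\le2$. The Gram matrix of the
vectors $\one_z$ for our seminorm is positive semidefinite, with trace at most
$SR^2$. Hence ${\bf E}\|F(\theta)\|^2\le2R^2/S$. Now integrate over $\theta$.
\finpf

For an integer vector $u$ and an integer $a$, consider the familiar inequality
\begin{equation}\label{split}
(u\cdot z-a)(u\cdot z-a-1)\ge0\qquad(z\in\{0,1\}^n).
\end{equation}
Since $z_l^2=z_l$, its left side is an affine function of $zz^T$. For
zero-one vectors $u$ these inequalities underlie the lower bounds in
\cite{Gri01,LRS15}. We use one large random vector $u$ and many values of $a$,
and obtain a curve of bounded degree that leaves the lift many times.

\begin{prop}\label{curve}
For each $\delta\in(0,1)$ there are integers $r$ and $c$ with the following
property. Let $C$ be a lift of $P(V)$, where $S=|V|\ge n^c$. Choose $w_z\in C$
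with $\pi(w_z)=zz^T$, and take $K$ and $R$ from Proposition \ref{normal}. If
a positive integer $s$ satisfies
\[
R^2s^5\le S^{1-9\delta},
\]
then there are a polynomial map $\Gamma:\R\to\R^V$ of degree at most $r$, and
$s$ distinct integers $a$, such that
\[
\Gamma(a)\in K,\qquad m(\Gamma)>0\mbox{ on }[a,a+\tfrac12],\qquad
w(\Gamma(a+\tfrac12))\notin C.
\]
\end{prop}

\pf
Define
\[
r=\lceil1/\delta\rceil,\qquad T=S^\delta,\qquad U=\lceil sT\rceil,\qquad
\eta=\frac1{U^3T}.
\]
Thus $R^2s^5\le S/T^9$ and $U\le2sT$. By taking $c$ large we can make $T$
exceed any prescribed polynomial in $n$, and we do so freely. Apply
Proposition \ref{hash} with $J=1$, and call the resulting row $u$. For
$k\in\Z$ and $t\in\R$, set
\[
X(k)=\frac1S\sum_{u\cdot z=k}\one_z,\qquad
Y(t)=\int_{-n/U}^{n/U}F(\theta)\exp(-2\pi it\theta)\,d\theta.
\]
The vectors $X(k)$ are the Fourier coefficients of $F$, and $Y(t)$ is real.
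Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{k\in\Z}\|X(k)-Y(k)\|^2\le2R^2/S.
\end{equation}
Since $F(\theta)$ has $\ell_1$-norm one, we also have
\begin{equation}\label{deriv}
|Y^{(j)}(t)|_1\le(7n/U)^{j+1}\qquad(j\ge0).
\end{equation}

Call an integer $k$ {\em good} if $\|X(k)-Y(k)\|\le\eta$. By
(\ref{parseval}), the number of other integers is at most
$2R^2U^6T^2/S\le128s/T\le s$.

The numbers $m(X(k))$, for $0\le k\le nU$, sum to one. By (\ref{parseval}) and
Cauchy--Schwarz, replacing $X$ by $Y$ changes this sum by at most
\[
\big(2(nU+1)R^2/S\big)^{1/2}\le(8n/T^8)^{1/2}\le1/4.
\]
Hence some integer $k_0\in[0,nU]$ satisfies
\[
\mu:=m(Y(k_0))\ge\frac1{2nU}.
\]
Write $\approx$ for equality up to an error $O(n^6/(TU))$, with an absolute
constant. For large $c$, such errors are arbitrarily small compared with
$\mu$. By (\ref{deriv}), we have $m(Y)\approx\mu$ on the interval
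$I=[k_0,k_0+6s]$.

Let $Y_r$ be the Taylor polynomial of $Y$ at $k_0$ of degree $r$. On $I$,
inequality (\ref{deriv}) gives
\[
\|Y-Y_r\|\le R|Y-Y_r|_1\le R(42n/T)^{r+1}\le R/S\le\eta.
\]
Here we used $T^r\ge S$, and $RU^3T\le8Rs^3T^4\le S$. Define
\[
\Gamma=Y_r+3\eta e.
\]
For good $k\in I$, the vector $\Gamma(k)-X(k)$ is within $2\eta$ of $3\eta e$.
It therefore lies in $K$, and so does $\Gamma(k)$. Moreover, (\ref{dual})
shows that $m(\Gamma)\approx\mu$ on $I$, so $m(\Gamma)$ is positive there.

The interval $I$ contains $2s$ disjoint triples $\{a,a+1,a+2\}$, of which at
least $s$ consist of good integers. Fix one of these, and let $g_z$ be the
left side of (\ref{split}). The vector $g$ is valid, and its entries are at
most $9n^2U^2$, since $0\le a\le2nU$. Consider $h(t)=\ip g{Y(t)}$. We have
$\ip g{X(k)}=(k-a)(k-a-1)m(X(k))$, so (\ref{dual}) gives
\[
h(a)\approx0,\qquad h(a+1)\approx0,\qquad h(a+2)\approx2\mu.
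\]
By (\ref{deriv}), $|h'''|\le9n^2U^2(7n/U)^4\approx0$. Quadratic interpolation
now yields
\[
\ip g{\Gamma(a+\tfrac12)}\approx h(a+\tfrac12)
\approx\frac{3h(a)+6h(a+1)-h(a+2)}8\approx-\frac\mu4.
\]
Thus $\pi(w(\Gamma(a+\frac12)))$ violates an affine inequality that holds on
$P(V)$.
\finpf

\pfof{Theorem \ref{main}}
We can suppose $\epsilon<1$. Take $\delta=\epsilon/9$, and $r,c$ as above. If
$S<n^c$ there is nothing to prove. Otherwise, we claim that the conclusion of
Proposition \ref{curve} forces $s\le r(d+1)$.

In case (a), let the describing polynomials $p_i$ have degrees $d_i$. Each
function $m(\Gamma)^{d_i}p_i(w(\Gamma))$ is a univariate polynomial of degree
at most $rd_i$. For each of the $s$ integers $a$, one of these polynomials has
different signs at $a$ and $a+\frac12$, counting zero as a sign. It is then
not identically zero, and has a root in $[a,a+\frac12]$. Hence $s\le rd$. In
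case (b), the polynomial $q(\Gamma)$ is nonzero at $a$, and vanishes where
$\Gamma$ leaves $K$. Hence $s\le r(d+1)$.

Taking $s=r(d+1)+1$, we conclude that $R^2s^5>S^{1-\epsilon}$. Substitute
$R=2N$ or $R=d+1$, and enlarge $c$ to absorb the constant factors.
\finpf

\noindent
(Because $r$ is constant, part (a) survives if we also allow exponential cone
and power cone constraints, counting each as one unit of degree. Indeed, each
changes its truth value a bounded number of times along a rational curve of
degree $r$, by o-minimality of the real exponential field \cite{Wil96}.)

We turn to approximation. The Lax conjecture, which Lewis, Parrilo and Ramana
\cite{LPR05} derived from a theorem of Helton and Vinnikov \cite{HV07}, can be
stated as follows.

\begin{thm}[\cite{HV07,LPR05}]\label{lax}
If $p$ is hyperbolic of degree $d$ with respect to $e$, then for any vectors
$v,w$ there are real symmetric $d$-by-$d$ matrices $G,H$ with
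\[
p(xe+yv+zw)=p(e)\det(xI+yG+zH)\qquad(x,y,z\in\R).
\]
\end{thm}

To prove Theorem \ref{robust}, we find many vectors with eigenvalues in
$[-1,1]$, every signed sum of which has a large eigenvalue. Such vectors form
a hyperbolic version of a random access code, for which Nayak \cite{Nay99}
proved an exponential bound in the matrix case. The last step below is the
argument of Ahlswede and Winter \cite{AW02}. Chernoff bounds for hyperbolic
polynomials are due to Song and Zhang \cite{SZ20}.

\bigskip

\pfof{Theorem \ref{robust}}
Let $V=\{0,1\}^n$, choose $w_z$ in the lift with $\pi(w_z)=zz^T$, and apply
Proposition \ref{normal} with $R=d+1$. Put $s=\lfloor n/(8\log_2n)\rfloor$. It
suffices to show that $R\ge1.7^s$, so we can suppose $R\le2^s$.

Take $A$ from Proposition \ref{hash}, with $J=s+1$ and $U=n^2$, and denote the
unit vectors of $\Z^J$ by $v_0,\ldots,v_s$. Let $k^*$ be a most frequent value
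of $Az$, and define
\[
X(k)=2^{-n}\sum_{Az=k^*+k}\one_z,\qquad \mu=m(X(0)),\qquad
\eta=2^{(1-n)/2}R.
\]
Then $m(X(k))\le\mu$ for all $k$, and
$\mu\ge(n^3+1)^{-s-1}\ge2^{-3n/8-o(n)}$. In particular, $\eta\le n^{-10}\mu$
for large $n$.

Fix a real even Schwartz function $\psi$ whose Fourier transform takes values
in $[0,1]$, equals one on $[-1,1]$, and vanishes outside $[-2,2]$. Put
$\kappa(t)=\psi(t/n)/n$, and for $1\le j\le s$ let
\[
Y_j(k)=\sum_{t,t'\in\Z}\kappa(t)\kappa(t')X(k-tv_0-t'v_j).
\]
By Poisson summation, this convolution multiplies the Fourier series of $X$ by
$\widehat\psi(n\theta_0)\widehat\psi(n\theta_j)$ for $|\theta|_\infty\le1/2$.
The multiplier is one for $|\theta|_\infty\le1/n$, so Proposition \ref{hash}
gives
\begin{equation}\label{close}
\|X(k)-Y_j(k)\|\le\eta\qquad(k\in\Z^J).
\end{equation}
The difference $Y_j(v_j\pm v_0)-Y_j(0)$ is a combination of vectors $X(k)$
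whose coefficients have absolute sum $O(1/n)$. Therefore
\begin{equation}\label{mass}
m(X(v_j\pm v_0))=(1+O(1/n))\mu.
\end{equation}

Write $\Delta X(k)=X(k+v_0)-2X(k)+X(k-v_0)$, and likewise for $Y_j$. Then
\[
\Delta Y_j(v_j)-\Delta Y_j(0)=\sum_{t,t'}c_{tt'}X(-tv_0-t'v_j),
\]
where
$c_{tt'}=(\kappa(t+1)-2\kappa(t)+\kappa(t-1))(\kappa(t'+1)-\kappa(t'))$.
Each of the three differences gains a factor $1/n$, and $\kappa$ decays
rapidly on the scale $n$, so
\begin{equation}\label{third}
\sum_{t,t'}|c_{tt'}|(1+t^2+t'^2)=O(1/n).
\end{equation}
Define
\begin{eqnarray*}
E_j&=&\sum_{t,t'}|c_{tt'}|X(-tv_0-t'v_j),\\
b&=&\Delta X(0)+\sum_{j=1}^s\big(2X(v_j)+E_j\big)+9\eta e,\\
W_j&=&X(v_j+v_0)-X(v_j-v_0).
\end{eqnarray*}
By (\ref{close}), the vector $\Delta X(0)-\Delta X(v_j)+E_j$ is within $8\eta$
of a nonnegative vector. It follows that
\[
b-X(v_j+v_0)-X(v_j-v_0)\in K\qquad(1\le j\le s).
\]
Hence $b$ and $b\pm W_j$ lie in $K$. From now on we take eigenvalues with
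respect to $b$, so those of each $W_j$ lie in $[-1,1]$.

For $\sigma\in\{0,1\}^s$, let $f(k)=\tau(\tau-1)$, where
$\tau=k_0+\sum_j\sigma_jk_j$. Then $f(Az-k^*)$ is the left side of
(\ref{split}) for some $u\in[0,n^3]^n$ and $a\in[0,n^4]$. As an affine
function of $zz^T$, its linear coefficients have absolute sum at most $4n^8$,
so it is at least $-4/n^2$ on $Q$. Thus
\[
g_z=f(Az-k^*)+4/n^2
\]
defines a valid vector, with entries $O(n^8)$. The function $f$ vanishes at
$0,v_0,\ldots,v_s$, while
\[
f(-v_0)=2,\qquad f(v_j+v_0)=2\sigma_j,\qquad f(v_j-v_0)=2-2\sigma_j.
\]
Put $W=\sum_j(2\sigma_j-1)W_j$. Using (\ref{mass}), (\ref{third}) and
$s=o(n)$, we obtain
\[
\ip gb\le(2+o(1))\mu,\qquad \ip gW\ge(2-o(1))s\mu,
\]
uniformly in $\sigma$. Since $\lambda_{\max}(W)b-W$ lies in the closure of
$K$, every signed sum $W$ satisfies $\lambda_{\max}(W)\ge(1-o(1))s$.

Finally, let $\Phi(y)=\sum_i\exp\lambda_i(y)$. Apply Theorem \ref{lax} to
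$b,y,W_j$. The matrix $H$ has norm at most one, so the Golden--Thompson
inequality
$\operatorname{tr}\exp(G\pm H)\le\operatorname{tr}(\exp G\exp(\pm H))$ gives
\[
\tfrac12\big(\Phi(y+W_j)+\Phi(y-W_j)\big)\le(\cosh1)\Phi(y).
\]
As $\Phi(0)\le R$, the average of $\Phi(W)$ over all signs is at most
$R(\cosh1)^s$. This average is also at least $\exp((1-o(1))s)$, and
$\exp(1)/\cosh1>1.76$.
\finpf

Theorem \ref{fixed} needs two steps. We first bound the degree of an
approximation without auxiliary variables, and then use averaging to remove
such variables from any lift.

Let $\cP$ be the space of polynomials of degree at most four on $\R^4$, and
$\cP_+$ the cone of nonnegative ones. Give $\cP$ the $\ell_1$-norm of the
coefficients and $\cP^*$ the dual norm, both written $|\cdot|$. For
$y\in\cP^*$, put
\[
\underline y=\min\{y(\phi):\phi\in\cP_+,\ |\phi|=1\}.
\]
Call a hyperbolicity cone $K'\subset\cP^*$ {\em $\delta$-accurate} if
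\[
\underline y>\delta|y|\quad\Longrightarrow\quad y\in K'
\quad\Longrightarrow\quad\underline y\ge-\delta|y|.
\]
Like Scheiderer's obstruction to semidefinite lifts \cite{Sch18}, the next
proof uses translates of a form that is not a sum of squares. Its matrix step
is a quantitative variant of Donoghue's theorem that corners of a numerical
range are eigenvalues \cite{Don57}.

\begin{prop}\label{corner}
There is a constant $\gamma_0>0$ such that, for all small $\delta>0$, any
hyperbolic polynomial on $\cP^*$ with a $\delta$-accurate cone has degree
$d\ge\delta^{-\gamma_0}$.
\end{prop}

\pf
By Hilbert's theorem, the sums of squares form a proper closed subcone of the
nonnegative quartic forms on $\R^4$. By Straszewicz's theorem, some form $f$
outside this subcone spans an exposed ray. An exposing functional is a finite
sum of point evaluations. So there is a finite set $Z$ such that the
nonnegative quartic forms vanishing on $Z$ are exactly the nonnegative
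multiples of $f$. No nonzero quadratic form vanishes on $Z$, since $f$ would
then be a square. In particular $Z$ spans $\R^4$, so $f$ is not convex.

Write $\phi_0,\ldots,\phi_4$ for the homogeneous parts of $\phi\in\cP$, and
$\omega(\phi)$ for the integral of $\phi_4$ over the unit sphere. As $f$ is not
convex, we can fix $u,v\in\R^4$ such that the coefficient $h(\phi)$ of $t^2$
in $\phi_4(u+tv)$ satisfies $h(f)<-\omega(f)$. Define the translations
$T_s\phi=\phi(\cdot+su)$, and for $\rho>0$ the functionals
\[
b_\rho(\phi)=\rho^{-4}\phi(0)+\rho^{-2}\sum_{z\in Z}\sum_{j=-2}^2\phi(jz),
\qquad e_\rho=b_\rho+\omega.
\]

We need some estimates for $\phi\in\cP_+$ and $\rho\le1$. Abbreviate
$b=b_\rho(\phi)$ and $\omega=\omega(\phi)$, and let $\lesssim$ hide constants
independent of $\phi$ and $\rho$. Interpolation along lines gives
$|\phi_i(z)|\lesssim\rho^2b$ for $z\in Z$. Consequently
\begin{equation}\label{even}
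\phi_0\le\rho^4b,\qquad|\phi_2|\lesssim\rho^2b,\qquad|\phi_4|\lesssim\omega,
\qquad h(\phi)+\omega\lesssim b.
\end{equation}
The last inequality holds by compactness, since $h+\omega$ is negative on
every nonzero nonnegative quartic form vanishing on $Z$. The odd part of
$\phi$ is bounded in absolute value by the even part. On the ball of radius
$\theta\rho$, this gives, uniformly for $0<\theta\le1$,
\begin{equation}\label{odd}
\theta\rho|\phi_1|+(\theta\rho)^3|\phi_3|\lesssim\rho^4(b+\theta^4\omega).
\end{equation}
Taking $\theta=1$ shows that $|\phi|\lesssim b+\omega$ and
$\phi(\rho u)\lesssim\rho^4(b+\omega)$. Since also
\[
\phi(jz+\rho u)\le\phi(jz+\rho u)+\phi(jz-\rho u)
=2\phi(jz)+O(\rho^2|\phi|),
\]
we deduce $e_\rho(T_\rho\phi)\lesssim b+\omega$. Taking $\theta$ to be a small
constant instead, (\ref{even}) and (\ref{odd}) give
\[
\rho^{-2}(T_\rho\phi)_2(v)
=h(\phi)+O(\rho^{-2}|\phi_2|+\rho^{-1}|\phi_3|)\le O(b)-\omega/2.
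\]

Now set $y_\rho(\phi)=e_\rho(\phi)+L\rho^{-2}\phi_2(v)$. If we choose the
constant $L$ large, and then $M\ge1$ large, the following inequalities hold on
$\cP_+$:
\begin{equation}\label{three}
\pm(y_\rho-e_\rho)\le Mb_\rho,\qquad
y_\rho\ge\tfrac12e_\rho-M\omega,\qquad
y_\rho\circ T_\rho\le Mb_\rho-\omega.
\end{equation}
The first follows from (\ref{even}), and the third from the two estimates for
$T_\rho\phi$. For the second, use
$\phi_0+t^2\phi_2(v)+t^4\phi_4(v)\ge0$ with $t^2=2L\rho^2$.

Let $K'$ be the given cone. For $x\in\cP^*$ and $0\le s\le2$, let $\nu_s(x)$
be the number of negative eigenvalues of $x\circ T_s$. By Theorem \ref{lax},
the number of negative eigenvalues of a vector is the same with respect to
every point of $K'$, and does not increase when we add a point of $K'$.

We shall fix a small constant $\kappa>0$, then a large constant $a\ge2$, and
finally a small constant $\rho_0\le1$, and work in the range
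$\delta^{1/5}\le\rho\le\rho_0$. Every functional $x$ below has norm
$O(\rho^{-4})$, so $\delta|x|=O(\rho)$. Since $|\phi|\lesssim e_\rho(\phi)$ on
$\cP_+$, accuracy gives, for small $\rho_0$,
\begin{equation}\label{transfer}
x\ge\tfrac\kappa2e_\rho\mbox{ on }\cP_+\quad\Longrightarrow\quad
x\circ T_s\in K'.
\end{equation}

Apply Theorem \ref{lax} to the compositions of $e_\rho,b_\rho,y_\rho$ with
$T_s$, obtaining matrices $I,B,Y$. By (\ref{three}) and (\ref{transfer}), we
have $-\kappa I\preceq B\preceq(1+\kappa)I$ and
\[
\pm(Y-I)\preceq M(B+\kappa I),\qquad
Y\succeq(\tfrac12-\kappa)I-M(I-B).
\]
Consider the two spectral subspaces of $B$ belonging to eigenvalues below
$\kappa$, and to eigenvalues at least $1-\kappa$. Unit vectors $\xi$ in the
first and $\xi'$ in the second are orthogonal, and satisfy
\begin{gather*}
\xi^TY\xi\ge1-2M\kappa,\qquad \xi'^TY\xi'\ge\tfrac12-(M+1)\kappa,\\
|\xi^TY\xi'|=|\xi^T(Y-I)\xi'|\le M\sqrt{2\kappa(1+2\kappa)}.
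\end{gather*}
For small $\kappa$, therefore, $Y$ is positive definite on the sum of these
subspaces. Counting the remaining dimensions gives
\[
\nu_s(y_\rho)\le\nu_s\big(\kappa b_\rho-(1-\kappa)\omega\big)
-\nu_s\big((1-\kappa)b_\rho-\kappa\omega\big).
\]
On $\cP_+$ we have $b_{a\rho}\le a^{-2}b_\rho$ and $b_{\rho/a}\ge a^2b_\rho$.
So, for large $a$, implication (\ref{transfer}) applies to each of
\begin{gather*}
\big(\kappa b_\rho-(1-\kappa)\omega\big)-(b_{a\rho}-\omega),\\
\tfrac\kappa2(b_{\rho/a}-\omega)-\big((1-\kappa)b_\rho-\kappa\omega\big),
\qquad
\tfrac12(b_{\rho/a}-\omega)-y_\rho\circ T_\rho.
\end{gather*}
We conclude, for $0\le s\le1$, that
\[
\nu_s(y_\rho)\le\nu_s(b_{a\rho}-\omega)-\nu_s(b_{\rho/a}-\omega),\qquad
\nu_s(b_{\rho/a}-\omega)\le\nu_{s+\rho}(y_\rho).
\]
These counts are semicontinuous in $s$ and lie between $0$ and $d$.
Integrating, we see that $D(\rho)=\int_0^1\nu_s(b_\rho-\omega)\,ds$ satisfies
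\[
2D(\rho/a)\le D(a\rho)+\rho d.
\]
Put $\rho_j=\rho_0a^{-2j}$. Since $\sum_j2^j\rho_j\le2$, iteration gives
$2^{j+1}D(\rho_j/a)\le3d$ as long as $\rho_j\ge\delta^{1/5}$.

On the other hand, $(b_{\rho_j/a}-\omega)\circ T_s$ takes the fixed negative
value $-\omega(f)$ at $T_{-s}f\in\cP_+$. By accuracy it lies outside the
closure of $K'$, so $D(\rho_j/a)\ge1$. Thus $3d\ge2^{j+1}$, and the largest
admissible $j$ proves the result for any $\gamma_0<1/(10\log_2a)$.
\finpf

\pfof{Theorem \ref{fixed}}
Consider a hyperbolic lift of degree $d$, and put $R=d+1$. We can suppose
$R\le\epsilon^{-1/8}$. Define
\[
\delta=(\epsilon R^4)^{1/9}\le\epsilon^{1/18},\qquad\sigma=\delta^2/R,
\]
so that $\epsilon=\delta\sigma^4$. By Proposition \ref{corner}, it suffices to
construct an $O(\delta)$-accurate hyperbolicity cone of degree at most $R$.
All implied constants below are absolute.

Divide $[0,1]^{20}$ into cubes of side at most $\epsilon$, and let $V$ be the
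set of their centers. For $z\in V$, choose $w_z$ in the lift with $\pi(w_z)$
within $2\epsilon$ of $(z^\alpha)$, and apply Proposition \ref{normal}. Adding
$\sum y_z^2$ to $\|y\|^2$, we can suppose that the seminorm is a norm, with
$\|\one_z\|\le2R$. Let $G:\R^{20}\to\R^V$ equal $\one_z$ on the cube centered
at $z$, and vanish outside $[0,1]^{20}$.

Let $A$ be a $4$-by-$20$ matrix of independent standard Gaussians. The image
under $A$ of the measure $G(x)\,dx$ has Fourier transform
$F(\theta)=\widehat G(A^T\theta)$. The vector $A^T\theta$ has density at most
$|\theta|^{-20}$, so Plancherel's theorem gives
${\bf E}\|F(\theta)\|^2=O(R^2|\theta|^{-20})$. Since also $\|F\|\le2R$, we have
\[
{\bf E}\int_{\R^4}(1+|\theta|)^5\|F(\theta)\|\,d\theta=O(R).
\]
The same argument, applied to $m(F)$, gives the bound $O(1)$. By Markov's
inequality we can fix a matrix $A$ of norm $O(1)$ for which both integrals
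obey these bounds.

The image measure then has a nonnegative $C^5$ density. Its derivatives up to
order five are $O(R)$, and those of its coordinate sum are $O(1)$. That sum is
a probability density supported in a ball of radius $O(1)$. So it exceeds a
positive constant on a ball of constant radius about some point $\xi_0=O(1)$.
Dividing the density at $\xi_0+\xi$ by its coordinate sum, we obtain
probability vectors $X(\xi)$ whose derivatives up to order five are $O(R)$.
Each $X(\xi)$ is supported on points $z$ with $Az=\xi_0+\xi+O(\epsilon)$.

Let $Y$ be the Taylor polynomial of degree four of $\xi\mapsto X(\sigma\xi)$
at the origin. For some constant $c$ and all $|\xi|\le1/\delta$,
\[
\|Y(\xi)-X(\sigma\xi)\|\le cR\sigma^5|\xi|^5\le c\delta\sigma^4|\xi|^4.
\]
Hence
\[
\Gamma(\xi):=Y(\xi)+c\delta\sigma^4(1+|\xi|^4)e\in K\qquad(|\xi|\le1/\delta).
\]
The coordinates of $\Gamma$ belong to $\cP$, so $y\mapsto y(\Gamma)$ is a
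linear map from $\cP^*$ to $\R^V$. The preimage $K'$ of $K$ is nonempty, and
is thus the hyperbolicity cone of the polynomial $q(y(\Gamma))$. It remains to
check its accuracy.

If $\phi\in\cP$ is nonnegative on the ball of radius $1/\delta$, then
comparing values of $\phi(\xi)/|\xi|^4$ along rays shows that
$\phi+c'\delta|\phi||\xi|^4\in\cP_+$, for a constant $c'$. So if $\underline y$
exceeds a large enough multiple of $\delta|y|$, then $y$ is positive on every
such nonzero $\phi$. By separation, $y$ is a nonzero nonnegative combination
of evaluations at points of this ball, and hence $y\in K'$.

Conversely, consider $\phi\in\cP_+$ with $|\phi|=1$. The polynomial
$\phi((Ax-\xi_0)/\sigma)$ is nonnegative, with coefficients $O(\sigma^{-4})$.
It defines a linear function that is nonnegative on ${\cal M}$. Adding a
constant $O(\epsilon\sigma^{-4})=O(\delta)$ yields a valid vector $g$ with
\[
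g_z=\phi((Az-\xi_0)/\sigma)+O(\delta),\qquad\max_zg_z=O(\sigma^{-4}).
\]
For $|\xi|\le1$, inequality (\ref{dual}) and the support property of $X$ give
\[
\ip g{\Gamma(\xi)}=\ip g{X(\sigma\xi)}+O(\delta)=\phi(\xi)+O(\delta).
\]
So the polynomials $\ip g\Gamma$ and $\phi$ differ by $O(\delta)$ in $\cP$.
Every $y\in K'$ satisfies $\ip g{y(\Gamma)}\ge0$, and therefore
$y(\phi)\ge-O(\delta)|y|$.
\finpf

\pfof{Corollary \ref{tsp}}
Restricting the coordinates of $x$ to $L$ binary digits in the definition of
${\cal M}$ gives a polytope ${\cal M}_L$ within distance $O(2^{-L})$ of
${\cal M}$. The digits of all the monomials $x^\alpha$ are computed by a
Boolean circuit of size $L^{1+o(1)}$ \cite{SS71}. Thus ${\cal M}_L$ is an
affine image of the convex hull of the solutions of a 3SAT formula of that
size. The standard reduction to Hamiltonian cycles, as used in \cite{FMPTW},
expresses such a hull as an affine image of a face of the traveling salesman
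polytope, with a number of cities linear in the size of the formula. Passing
to faces and affine images does not increase the degree of a hyperbolic lift.
Now apply Theorem \ref{fixed}, with $L=n^{1-o(1)}$.
\finpf

Unlike Theorem \ref{main}, the two approximation theorems depend on
hyperbolicity. For Theorem \ref{fixed} this is clear, since ${\cal M}$ is
semialgebraic. For Theorem \ref{robust}, note that $P_n$ has at most $2^{n^3}$
facets. Write them as $\ell_i\le1$, where each affine function $\ell_i$ maps
$P_n$ onto $[0,1]$. The single convex polynomial inequality
\[
\sum_i\ell_i^{\,2n^{15}}\le2^{n^3}
\]
holds on $P_n$ and implies $\ell_i\le1+\frac12n^{-12}$ for all $i$. At the
centroid of $P_n$ we have $1-\ell_i\ge1/(n^2+1)$, so the set this inequality
defines lies within distance $n^{-10}$ of $P_n$.

We do not know the best exponents in Theorem \ref{main}. Our arguments also
leave open whether hyperbolic lifts of the perfect matching polytope need
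exponential degree, and whether Theorem \ref{robust} has an analogue for
approximation within a constant factor.

\end{document}
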